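\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\spm}{\sideset{}{^\pm}\sum}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[R\'enyi entropies of several arcs]{R\'enyi entropies of several arcs\\ in the Calogero--Sutherland ground state}
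\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper determines the asymptotics, down to the constant order, of the integer R\'enyi entropies of a union of arcs in the ground state of the Calogero--Sutherland gas. The answer is the theta-function formula that conformal field theory predicts for a Luttinger liquid. We prove it at every coupling, and hence at every value of the Luttinger parameter.

The state in question describes $N$ bosons on the unit circle. For $\lambda>0$ it is
\begin{equation}\label{psi}
\psi = c_{N,\lambda}\prod_{j<k}\bigl|e^{i\theta_j}-e^{i\theta_k}\bigr|^\lambda ,
\end{equation}
which we regard as a function of an $N$-point set, normalized in $L^2$. Sutherland \cite{Suth} found it as the ground state of
$$
-\sum_j \partial_{\theta_j}^2+\sum_{j<k}\frac{\lambda(\lambda-1)}{2\sin^2\frac12(\theta_j-\theta_k)} .
$$
The density $\psi^2$ is the circular ensemble with $\beta=2\lambda$, and the Luttinger parameter is $1/\lambda$. When $\lambda=1$, $\psi$ is the modulus of a Slater determinant.

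Let $z_1,\dots,z_{2m}$ be distinct points of the circle in anticlockwise order, and let $I_j$ be the arc from $z_j$ to $z_{j+1}$. Put $A=I_1\cup I_3\cup\dots\cup I_{2m-1}$. For finite sets $X\subset A$ and $Y\subset A^c$, define $\Psi(X,Y)=\psi(X\cup Y)$ if there are $N$ points in all, and $\Psi(X,Y)=0$ otherwise. This is the kernel of a Hilbert--Schmidt operator. The reduced density matrix of $A$ and its R\'enyi entropies are
$$
\rho_A=\Psi\Psi^* \qquad\text{and}\qquad S_n(A)=\tfrac1{1-n}\log\Tr\rho_A^n .
$$

Two arcs and $n=2$ already show how the coupling enters.

\begin{theorem}\label{T:intro}
Let $m=2$ and set
$$
\xi=\frac{|z_1-z_2||z_3-z_4|}{|z_1-z_3||z_2-z_4|},\qquad
y=\frac{{}_2F_1(\frac12,\frac12;1;1-\xi)}{{}_2F_1(\frac12,\frac12;1;\xi)},\qquad
\vartheta(y)=\sum_{k\in\Z}e^{-\pi yk^2}.
$$
Then for every $\lambda>0$,
$$
\lim_{N\to\infty}\frac{\Tr\rho_{I_1\cup I_3}^2}{\Tr\rho_{I_1}^2\,\Tr\rho_{I_3}^2}
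=(1-\xi)^{-1/4}\,\frac{\vartheta(\lambda y/2)\,\vartheta(2y/\lambda)}{\vartheta(y)^2}.
$$
\end{theorem}

Corollary~\ref{C:two} extends this to all integers $n\ge2$. Both follow from Theorem~\ref{T:main}, which gives $\Tr\rho_A^n$ up to a factor $1+o(1)$ for any number of arcs. It involves one constant, which depends only on $\lambda$ and $n$.

For a single arc, the prediction of Calabrese and Cardy \cite{CC} sees only the central charge, which is $1$ for all Luttinger liquids. Furukawa, Pasquier and Shiraishi \cite{FPS} observed that two intervals also detect the Luttinger parameter, and proposed the formula in Theorem~\ref{T:intro}. Calabrese, Cardy and Tonni \cite{CCT} found the formula for all integer $n$, and Coser, Tagliacozzo and Tonni \cite{CTT} for any number of intervals. These are computations for the compactified free boson. That they describe a microscopic interacting system has been tested numerically \cite{ATC,FPS}; see also \cite{CS} for one interval in a lattice version of \eqref{psi}. The recent preprints \cite{P1,P2} take the computations further, for the continuum boson and for the radius that corresponds to the XX chain.

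The rigorous results that we know of concern free systems; see, for example, \cite{JK,LSS,LX}. For free fermions on a circle the traces are products of Toeplitz determinants \cite{CMV,Sug}, but the theta-function factor is then absent. It is present in the XX chain, where Fagotti and Calabrese \cite{FC} obtained exact finite formulae. We know of no earlier proof of the theta-function formula in an interacting model.

Our method is to compare a general $\lambda$ with $\lambda=1$, one length scale at a time. Short scales contribute a constant for each endpoint, whatever the geometry. Long scales contribute a Gaussian term that does not depend on $\lambda$. What remains is a sum over the numbers of particles in the arcs, and this produces the theta function.

For the short scales we combine McCann's displacement convexity \cite{McC} with Widman's hole-filling argument \cite{Wid}. Optimal transport was applied to uniqueness questions for the log-gas in \cite{Ass,EHL}. The idea that regularity theory for a nonlocal equation controls the influence of distant particles is due to Erd\H{o}s and Yau \cite{EY}; see also \cite{Bou}. For the long scales we integrate by parts, as Johansson did \cite{Joh}. The method needs $n$ to be an integer, so it does not give the von Neumann entropy. It also does not evaluate the constant when $\lambda\neq1$.

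\section{Preliminaries}

We fix $\lambda$, an integer $n\ge2$ and the endpoints, and take $N$ large. Constants $c,C>0$ depend only on the fixed data. We write $F\lesssim G$ for $|F|\le CG$ and $F\lessapprox G$ for $|F|\le(\log N)^CG$. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. Put
$$
D_0=(\log N)^3,\quad D=(\log N)^{20},\quad g=(n-1)(m-1),\quad \Delta=\tfrac16\bigl(n-\tfrac1n\bigr).
$$
We identify the circle with $\R/N\Z$, so that the endpoints become $0=a_1<\dots<a_{2m}<a_{2m+1}=N$.

Multiplying kernels gives
\begin{equation}\label{replica}
\Tr\rho_A^n=\int\prod_{r\in\Z/n\Z}\psi(X_r\cup Y_r)\,\psi(X_{r+1}\cup Y_r)\,dX_r\,dY_r .
\end{equation}
Let $p_{r,j}$ be the number of points of $X_r\cup Y_r$ in $(0,a_j)$. We call the array $p$ a \emph{sector} and write $W_\lambda(p)$ for its contribution to \eqref{replica}. The sets $X_r$ must all have the same size. Therefore the array $q=q(p)$ defined by
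$$
q_{r,j}=(p_{r,j+1}-p_{r,j})-(p_{0,j+1}-p_{0,j})
$$
belongs to the lattice
$$
\Lambda=\Bigl\{q\in\Z^{n\times 2m}:\ q_{0,j}=0,\ \ \sum_{j\text{ odd}}q_{r,j}=\sum_{j\text{ even}}q_{r,j}=0\Bigr\}.
$$
A sector is determined by $q$ and the row $p_{0,\cdot}$. We also need the quadratic form
$$
s(q)=\sum_r\ \sum_{\substack{i<j\\ i\text{ even},\ j\text{ odd}}}q_{r,i}\,(q_{r+1,j}-q_{r,j}).
$$

Let $\Sigma$ be the compact Riemann surface of $w^n=\prod_j(z-z_j)^{(-1)^{j+1}}$, which has genus $g$. The preimage of the unit circle cuts it into $n$ inner and $n$ outer discs. Number them so that the $r$th inner disc is bounded by lifts $I_{r,j}$ of the arcs $I_j$, and the $r$th outer disc by $I_{r+1,j}$ for odd $j$ and $I_{r,j}$ for even $j$.

In this cell structure a cocycle is an integer array with sum zero around every disc. The coboundaries are the cocycles that do not depend on $r$. Hence $\Lambda=H^1(\Sigma,\Z)$. To compute the intersection form, represent $q$ by a closed form whose restriction to $I_{r,j}$ is $q_{r,j}$ times a fixed probability density on $I_j$. By Stokes' theorem, a disc whose sides carry the values $(\alpha_j)$ and $(\alpha_j')$ contributes $\pm\frac12\sum_{i<j}(\alpha_i\alpha_j'-\alpha_j\alpha_i')$, with opposite signs for inner and outer discs. It follows that the arrays supported on odd $j$ form an isotropic sublattice, as do those supported on even $j$. It also follows that the odd and even parts of $q$ pair to $\pm s(q)$.

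The intersection form is unimodular, so dual bases of these two sublattices determine a canonical homology basis. Let $\tau=\tau_1+i\tau_2$ be its period matrix. Let $\ba,\bb\in\Z^g$ be the periods of $q$, with $\ba$ corresponding to odd $j$. Writing $\cE(q)$ for the squared $L^2$ norm of the harmonic form in the class $q$, we have
\begin{equation}\label{hodge}
s(q)=\pm\,\ba\cdot\bb,\qquad
\cE(q)=\ba\cdot\tau_2\ba+(\bb-\tau_1\ba)\cdot\tau_2^{-1}(\bb-\tau_1\ba).
\end{equation}
The second identity is a consequence of Riemann's bilinear relations.

The point of comparison is the following consequence of the Fisher--Hartwig theorem; compare \cite{CMV,Sug}.

\begin{lemma}\label{L:free}
There is a constant $C_{1,n}>0$ such that
\begin{equation}\label{free}
\sum_p(-1)^{s(q(p))}W_1(p)=(1+o(1))\bigl(C_{1,n}N^{-\Delta}\bigr)^m\prod_{i<j}|z_i-z_j|^{(-1)^{i+j}\Delta}.
\end{equation}
Moreover, $\sum_pW_1(p)\asymp N^{-m\Delta}$.
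\end{lemma}

\begin{proof}
Multiply $\Psi(X,Y)$ by $-1$ for each pair $x\in X$, $y\in Y$ with $y<x$, and call the result $\Psi_f$. The left side of \eqref{free} is $\Tr(\Psi_f\Psi_f^*)^n$. Up to one-particle phases, $\Psi_f$ is the kernel of the Slater determinant of $1,z,\dots,z^{N-1}$. If $K$ is the $N\times N$ Toeplitz matrix of $1_A$, this trace is therefore
$$
\det\bigl(K^n+(1-K)^n\bigr)=\prod_\alpha\det\bigl(1+(e^{2\pi i\alpha}-1)K\bigr),
$$
where $n\alpha$ runs from $-\frac{n-1}2$ to $\frac{n-1}2$ in unit steps. Each factor is the Toeplitz determinant of $e^{2\pi i\alpha1_A}$ with $|\alpha|<\frac12$. By \cite[Theorem~1.1]{DIK} it is asymptotic to
$$
e^{iN\alpha|A|}\,N^{-2m\alpha^2}\bigl[G(1+\alpha)G(1-\alpha)\bigr]^{2m}\prod_{i<j}|z_i-z_j|^{2(-1)^{i+j}\alpha^2},
$$
where $G$ is the Barnes function and $|A|$ is the angular measure of $A$. Since $\sum\alpha=0$ and $2\sum\alpha^2=\Delta$, this proves \eqref{free}.

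The sign that relates $\Psi$ to $\Psi_f$ depends only on the parities of the numbers of points in the $2m$ arcs. So $\Psi$ is a signed sum of $4^m$ operators $P\Psi_fP'$ with $P,P'$ orthogonal projections, and vice versa. The Schatten $2n$-norms of $\Psi$ and $\Psi_f$ are thus comparable.
\end{proof}

\begin{lemma}\label{L:cbe}
If $0<x_1<\dots<x_N<N$ have density $\psi^2$, then the probability that $\max_i|x_i-i|>D_0/4$ is negligible.
\end{lemma}

\begin{proof}
Let $h(x)=\operatorname{Im}\sum_k\log(1-e^{2\pi i(x_k-x)/N})$. The number of points in $(0,x)$ is $x+(h(x)-h(0))/\pi$. The independence of the Verblunsky coefficients \cite{KN} gives
$$
\E\,e^{\pm2h(x)}=\prod_{l=0}^{N-1}\frac{\Gamma(1+\lambda l)^2}{|\Gamma(1+\lambda l+i)|^2}\lesssim N^{1/\lambda};
$$
see \cite{BNR}, or Lemma~2.5 and the computation in \S4 of \cite{KR}. Apply Markov's inequality at the integer points $x$, and use the monotonicity of the counting function between them.
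\end{proof}

We use the following facts about log-concave laws \cite{Bor,BL,BGVV,CuS,SHD}.
\begin{itemize}
\item[(L1)] Marginals are log-concave. If the density is $e^{-H}$ on a convex set and $\nabla^2H\ge M>0$, then $\operatorname{Var}(\zeta\cdot x)\le\zeta\cdot M^{-1}\zeta$.
\item[(L2)] A real log-concave variable $U$ obeys $\PP(|U|>t\,\E|U|)\le Ce^{-ct}$ and $\PP(|U|<t\,\E|U|)\le Ct$, with absolute constants.
\item[(L3)] If $h$ is log-concave on $(0,\infty)$, then $\int_0^\infty s^kh(s)\,ds/\Gamma(k+1)$ is log-concave in $k>-1$.
\item[(L4)] Suppose that log-concave densities on $\R^k$ converge weakly to a law with a density $f$. Then $f$ is log-concave, and the densities converge uniformly on compact sets that avoid the boundary of its support. They are eventually bounded by $Ce^{-c|x|}$, and their moments converge.
\end{itemize}

The last preliminary is a form of displacement convexity. Its merit is that a single coupling works for every matrix $M$. Suppose $e^{-H}$ is a probability density on a polytope, and a face lies in $\{\phi=0\}$, where $\phi$ is affine and positive inside. We call $|\nabla\phi|^{-1}\int_{\rm face}e^{-H}$ the \emph{mass} of the face. It is the density of $\phi$ at $0+$.

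\begin{lemma}\label{L:OT}
Let $e^{-H}$ and $e^{-H'}$ be smooth positive probability densities on bounded open convex polytopes in $\R^k$. Assume they are continuous up to the boundary and have integrable gradients. Let $(x,x')$ be their optimal coupling for the quadratic cost. Then for every symmetric $M\ge0$,
$$
\E\bigl\langle\nabla H(x)-\nabla H'(x'),\,M(x-x')\bigr\rangle
$$
is at most a sum of terms, one for each face. A face $\{\phi=0\}$ of the first polytope contributes its mass times $\sup\langle\nabla\phi,M(x-x')\rangle_+$, where $x$ runs over the face and $x'$ over the second polytope. The faces of the second polytope contribute in the same way, with $x$ and $x'$ exchanged.
\end{lemma}

\begin{proof}
By Brenier's theorem $x'=\nabla\varphi(x)$, where $\varphi$ is convex on $\R^k$ and $\nabla\varphi$ takes values in the closure of the second polytope. Mollify $\varphi$ and apply the divergence theorem to $e^{-H}M(x-\nabla\varphi_\varepsilon)$. The matrices $\nabla^2\varphi_\varepsilon$ are non-negative and converge almost everywhere to the Alexandrov Hessian $S$. By Fatou's lemma,
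$$
\E\langle\nabla H(x),M(x-x')\rangle\le\E\Tr M(1-S)+\text{face terms}.
$$
Almost surely $S>0$, and the Hessian of the dual potential at $x'$ is $S^{-1}$ \cite{McC}. Add the corresponding inequality for $H'$ and use $S+S^{-1}\ge2$.
\end{proof}

\section{The basic interpolation}

The integrand in \eqref{replica} describes $n$ copies of the gas that have been cut at the endpoints and reconnected. We switch on the reconnection gradually, starting from the shortest distances. To make this possible, we let the cuts move.

Call a sector \emph{central} if $|p_{r,j}-a_j|\le D^2$ for all $r,j$, and fix such a sector. Take $n$ copies of $\R/N\Z$, called \emph{rings}. Ring $r$ carries particles $x_{r,1},\dots,x_{r,N}$ in cyclic order. It also carries \emph{markers} $y_{r,1},\dots,y_{r,2m}$, where $y_{r,j}$ lies between the particles labelled $p_{r,j}$ and $p_{r,j}+1$. The $n$ markers $y_{\cdot,j}$ form \emph{vertex} $j$. Each ring is taken modulo rotations, and unless stated otherwise we set $y_{r,1}=0$.

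The markers cut ring $r$ into segments $(r,1),\dots,(r,2m)$. Joining $(r+1,1)$, $(r,2)$, $(r+1,3)$, $(r,4),\dots$ end to end gives the $r$th \emph{twisted ring}. It has $N$ particles, but its circumference need not be $N$.

A \emph{bond} $b$ of \emph{span} $d\le N/2$ runs from a particle $b_-$ to its $d$th successor $b_+$, along a ring or a twisted ring. Its length is denoted by $s_b$. It is \emph{crossing} if it passes a marker. Bonds on the original rings are called \emph{straight}, and crossing bonds on twisted rings are called \emph{twisted}. In all sums, bonds of span exactly $N/2$ carry an extra factor $\frac12$. There are $O(d)$ crossing bonds of span $d$.

The \emph{displacement} $u$ is the vector with entries $x_{r,i}-i$ and $y_{r,j}-p_{r,j}$. For any vector $v$ indexed by the particles and markers, put
$$
v(b)=v_{b_+}-v_{b_-}+\sum\bigl(v(y_{r,j})-v(y_{r',j})\bigr),
$$
where the sum is over the vertices at which $b$ passes from a ring $r$ to another ring $r'$. Then $s_b=d+u(b)$. We write $\sum^\pm$ for the sum over twisted bonds minus the sum over crossing straight bonds. The rings and the twisted rings have the same total circumference. Hence, for every $d$ and $v$,
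\begin{equation}\label{cancel}
\spm_{\text{span }d}1=0\qquad\text{and}\qquad\spm_{\text{span }d}v(b)=0 .
\end{equation}
If $d=o(N)$, these identities hold at each vertex separately.

Let $V(s)=-\log|\sin(\pi s/N)|$. Given a function $\chi$ of the span with values in $[0,1]$, define
\begin{equation}\label{H}
H=2\lambda\sum_{\rm straight}V(s_b)+\lambda\spm\chi(d)V(s_b)=:\lambda\sum_bc_bV(s_b).
\end{equation}
Thus $c_b\ge1$ for straight bonds and $c_b=\chi(d)$ for twisted ones, and $H$ is convex. We only use the cutoffs $\chi_{t,\theta}$, where $t$ is a power of $2$ with $1\le t<N$ and $\theta\in[0,1]$. By definition, $\chi_{t,\theta}(d)$ equals $1$ for $d\le t/2$, equals $\theta$ for $t/2<d\le t$, and vanishes for $d>t$. These cutoffs form a path from $\chi\equiv0$ to $\chi\equiv1$. All estimates below are uniform in $t$, $\theta$ and the central sector.

Let $\osc v$ be the largest difference of $v$ between two particles of the same ring. Let $\Omega$ be the polytope of ordered configurations with $\osc u\le D$. We call its faces $u_i-u_{i'}=D$ the \emph{walls}. On $\Omega$ we have $|u|\le D+1$ and $s_b=d+O(D)$. Put
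$$
Z_\chi^\lambda(p)=\int_\Omega e^{-H}\Big/\Bigl(\int_{0<x_1<\dots<x_N<N}e^{-2\lambda\sum_{i<k}V(x_k-x_i)}\Bigr)^n,
$$
and let $\E$ refer to the law on $\Omega$ proportional to $e^{-H}$.

For $\chi\equiv1$, let $f_p^\lambda$ be the joint density of the markers at the point $y_{r,j}=a_j$. Then $Z_1^\lambda(p)f_p^\lambda$ is the part of $W_\lambda(p)$ that comes from $\osc u\le D$. Sectors that are not central have no such part. By Lemma~\ref{L:cbe} and the Cauchy--Schwarz inequality in \eqref{replica}, every bounded function $h$ on $\Lambda$ satisfies
\begin{equation}\label{reduce}
\sum_ph(q(p))W_\lambda(p)=\sum_{p\text{ central}}h(q(p))\,Z_1^\lambda(p)f_p^\lambda+\text{negligible}.
\end{equation}

When $\chi\equiv0$ the markers do not appear in $H$, and we also allow the markers at some or all of the vertices to be omitted. With no markers, the law is invariant under cyclic relabelling of each ring.

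Finally, we introduce the harmonic approximation to $H$:
$$
\cB(v,v')=\sum_bc_bV''(d)v(b)v'(b),\qquad \|v\|^2=\cB(v,v).
$$
It does not depend on $\lambda$. Let $\cB_0\le\cB$ be the same sum over straight bonds only, with unit weights. On each ring $\cB_0$ is circulant, with symbol comparable to $|\zeta|$ for $\zeta\in[-\pi,\pi]$. Consequently,
\begin{equation}\label{sob}
(\osc v)^2\lesssim\cB_0(v,v)\log N .
\end{equation}

\begin{lemma}\label{L:apriori}
The following hold for each of the systems above.
\begin{itemize}
\item[(i)] The masses of the walls are negligible.
\item[(ii)] $\E|\cB(z,u)|\lessapprox\|z\|$ for every deterministic vector $z$.
\item[(iii)] If $\gamma$ is a gap between consecutive particles that are at least $10D$ labels from every marker, then $\E\gamma^{-1-\lambda}\lessapprox1$.
\end{itemize}
\end{lemma}

\begin{proof}
First take $\chi\equiv0$ and drop the restriction $\osc u\le D$. Without markers, the event $\osc u>D_0/2$ is negligible by Lemma~\ref{L:cbe}, since it is invariant under relabelling. Each marker weights the law by the length of a gap. Gaps have mean one, so (L2) bounds the normalizing constant from below, and the event remains negligible. Let $\PP'$ be this law conditioned on $\osc u\le D_0$. The density of $u_i-u_{i'}$ is unimodal and has negligible integral beyond $D_0/2$. So the walls of $\PP'$ have negligible mass.

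Apply Lemma~\ref{L:OT} with $M=1$ to our system and $\PP'$. Every face other than a wall of $\PP'$ contributes nothing, because its inequality holds in both polytopes. Write $\delta=s-s'$ for the difference between the two lengths of a bond, and put $e_b=(V'(s)-V'(s'))\delta$. Since $V''(s)\ge s^{-2}$, we have $e_b\ge\delta^2/(ss')$. The lemma gives
\begin{equation}\label{global}
\E\Bigl[\sum_bc_be_b+\spm\chi(d)V'(s')\delta\Bigr]\le o(1).
\end{equation}

Let $K$ be a large constant. For crossing bonds with $d\le KD_0$ we use $0\le-V'(s)\le1/s$. This gives $-V'(s')\delta\ge-1$ for a straight bond, and $e_b+V'(s')\delta=V'(s)\delta\ge-1$ for a twisted one. There are $O(D_0^2)$ such bonds.

For $d>KD_0$, \eqref{cancel} allows us to replace $V'(s')$ by $V'(s')-V'(d)=O(D_0/d^2)$. As $e_b\gtrsim\min(\delta^2/d^2,|\delta|/d)$, we have
$$
|(V'(s')-V'(d))\delta|\le\tfrac12e_b+CD_0^2/d^2 .
$$
Thus \eqref{global} yields $\E\sum_{\rm straight}e_b\lesssim D_0^2\log N$. Since $ss'\lesssim DD_0d^2$, it follows that
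\begin{equation}\label{global2}
\E\,\cB_0(u-u',u-u')\lesssim DD_0^3\log N .
\end{equation}
By \eqref{sob}, $\E\osc u\lesssim(\log N)^{16}$. By (L2), each event $|u_i-u_{i'}|>D/2$ is negligible. Unimodality now gives (i).

For (ii), write
$$
\cB(z,u)=2\cB_0(z,u')+2\cB_0(z,u-u')+\spm\chi(d)V''(d)z(b)u(b).
$$
The last term is $\lessapprox\|z\|$ by the Cauchy--Schwarz inequality, and the middle one is controlled by \eqref{global2}. In the system without markers, $\cB_0(z,u)$ has mean zero by symmetry. Its variance is $\lesssim D^2\cB_0(z,z)$ by (L1), because $\nabla^2H\gtrsim D^{-2}\cB_0$ on $\Omega$. The particles under $\PP'$ have density $\lessapprox1$ with respect to that system. This controls the first term.

For (iii), take a block of $\lceil3D\rceil$ consecutive gaps $\gamma'$ that includes $\gamma$, and let $\sigma$ be its total length. The vector field $\cX=\sigma\partial_\gamma-\sum\gamma'\partial_{\gamma'}$ moves only the particles inside the block, and its divergence is $O(D)$. Integrating by parts and using (i), we get $\E\,\cX H=O(D)$. The bond $\gamma$ contributes at least $c/\gamma$ to $-\cX H$. Every other bond with an end inside the block contributes at least $-C\min(1,D/s_b)$, and the remaining bonds contribute nothing. Hence $\E\gamma^{-1}\lessapprox1$.

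The function $V(s)+\log s$ is convex. So by (L1) the density of $\gamma$ is $s^{2\lambda}$ times a log-concave function. Then (L3) gives $\E\gamma^{-1-\lambda}\lesssim(\E\gamma^{-1})^{1+\lambda}$.
\end{proof}

We next show that the neighbourhood of a vertex forgets the rest of the system. Let $R_*=\lfloor\varepsilon N\rfloor$, where $\varepsilon$ is small compared with the angular lengths of all the arcs involved. Near vertex $j$, we label the particles of ring $r$ by $i-p_{r,j}$. The \emph{ball} $B_R$ consists of the markers of the vertex and the particles whose new label has modulus at most $R$. We call $B_{R_*}$ a \emph{star}. At even vertices we renumber the rings by $r\mapsto-r$. All stars then have the same bonds.

\begin{proposition}\label{P:local}
Consider two systems with the same $\lambda$ and $n$, in one of the following situations.
\begin{itemize}
\item[(a)] They have the same cutoff, with $t\le N^{0.96}$. Their particle numbers are $N$ and $N'\in[N,2N]$, and their endpoints and sectors may differ. One star is chosen in each. If $\chi\equiv0$, markers may be omitted, provided that the chosen stars both have markers or both lack them.
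\item[(b)] They have $\chi\equiv1$ and differ only in their central sectors. All stars are chosen.
\end{itemize}
Then there is a coupling such that, in each chosen star,
$$
E(R):=\E\sum_{b\subset B_R}c_b\frac{(s_b-s_b')^2}{s_bs_b'}\lessapprox\Bigl(\frac RN\Bigr)^c
\qquad\text{for }N^{0.96}\le R\le\frac{R_*}{100}.
$$
\end{proposition}

\begin{proof}
\emph{The coupling.} In each system, condition on everything outside the chosen stars. Within a star, shift the displacements on each ring so that the particle just before the star has displacement zero. In case (b), condition also on the differences between the displacements of the $n$ markers, and shift each ring by a further $O(D)$ to make them equal. The markers of a vertex then have a single common coordinate.

Sample the conditioning data of the two systems independently, and couple the conditional laws by Lemma~\ref{L:OT}. Put $w=u-u'=O(D)$, $\delta_b=s_b-s_b'$ and $\kappa_b=c_b/(s_bs_b')$.

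Fix a chosen star and $N^{0.96}\le R\le R_*/8$. Let $\eta$ equal $1$ on $B_R$, vanish outside $B_{2R}$, and be linear in the label in between. Let $\bar w$ be the mean of $w$ with weights $\eta^2$. It is taken over each ring separately in case (a), and over the whole star in case (b). Set $f=w-\bar w$ and $z=\eta^2f$. Then $z=Mw$ with $M$ symmetric and non-negative.

Faces on which two particles meet have no mass. On a face where a marker meets a particle, we have $M\nabla\phi=\nabla\phi$, and $\phi\ge0$ in both systems. Such a face contributes nothing. The walls contribute a negligible amount after averaging over the conditioning, by Lemma~\ref{L:apriori}(i).

By \eqref{cancel}, $\langle\nabla H,z\rangle=\lambda\sum c_b(V'(s_b)-V'(d))z(b)$, and only $O(RN)$ terms are non-zero. Up to an error $O(D/N^2)$, the difference $V'(s)-V'(d)$ equals $1/d-1/s$ if $d\le R_*/4$, and equals $0$ otherwise. Lemma~\ref{L:OT} therefore gives
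\begin{equation}\label{weak}
\E\sum_{d\le R_*/4}\kappa_b\,\delta_b\,z(b)\le CD^2R/N .
\end{equation}

\emph{A Caccioppoli inequality.} Let the subscripts $\pm$ denote values at $b_\pm$. If $\eta_+=\eta_-$, the summand in \eqref{weak} is $\kappa_b\eta_+^2\delta_b^2$. In case (a) this covers all twisted bonds of non-zero weight. For the other bonds $\delta_b=f_+-f_-$, and
\begin{align}
\delta_bz(b)&=(\eta_+f_+-\eta_-f_-)^2-f_+f_-(\eta_+-\eta_-)^2\label{id1}\\
&=\eta_+^2\delta_b^2+\delta_bf_-(\eta_+^2-\eta_-^2).\label{id2}
\end{align}
We bound the contribution of the last term in one identity or the other.

Consider first the $O(RD)$ bonds with $\eta_+\ne\eta_-$ and $d\le KD$, where $K$ is a large constant. If $\min(s,s')\ge R^{-1/4}$, then \eqref{id1} gives an error $\lessapprox R^{-3/2}$ for each bond. Otherwise we use \eqref{id2} and $|\delta|/(ss')\le1/\min(s,s')$. By Lemma~\ref{L:apriori}(iii), the expected error is then $\lessapprox R^{-1-\lambda/4}$ for each bond. In total these bonds cost $\lessapprox R^{-c}$.

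For $d>KD$ we have $\kappa_b\asymp d^{-2}$ whenever $c_b\ge1$, and we use \eqref{id1}. One end of the bond lies in $B_{2R}$. Sorting the other end into dyadic shells, we bound the error by $C\sum_{l\ge0}2^{-l}\mu_0\mu_l$, where $\mu_l$ is the average of $|f|$ over the particles of the star in $B_{2^{l+1}R}$. The terms with $2^{l+1}R>R_*/100$ add up to $\lessapprox R/N$.

Let $\sigma(R)^2$ be the variance of $w$ over the particles of $B_R$; in case (a), take the sum of the variances on the separate rings. Telescoping gives $\mu_l\lesssim D/R+\sum_{k\le l+1}\sigma(2^kR)$. Now consider the bonds that join $B_R$ to $B_{4R}\setminus B_{3R}$. The straight ones have $\kappa_b\gtrsim R^{-2}$ and join every particle of $B_R$ to every particle of that shell on the same ring. In case (b) the twisted ones also have $\kappa_b\gtrsim R^{-2}$, and they link each ring to the next. Hence
$$
\E\,\sigma(R)^2\lesssim E(4R)-E(R).
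$$
Collecting these estimates, we find $c_0>0$ such that
\begin{equation}\label{cacc}
E(R)\le C\sum_{l\ge0}2^{-l/2}\bigl[E(2^{l+2}R)-E(2^lR)\bigr]+(\log N)^C(R/N)^{c_0},
\end{equation}
where the sum is restricted to $2^lR\le R_*/100$. Using only $f=O(D)$ instead, we also get $E(R)\lessapprox1$ for $R\le R_*/8$.

\emph{Filling the hole.} Put $E_l=E(2^lR)$, and let $l_*$ be the last index with $2^{l_*}R\le R_*/100$. Let $0<c<\min(c_0,\frac14)$. Apply \eqref{cacc} at radius $2^lR$, multiply by $2^{-cl}$, and sum over $0\le l\le l_*$. Summation by parts gives
$$
\sum_{l\le l_*}2^{-cl}E_l\le C(4^c-1)\sum_{l\le l_*}2^{-cl}E_l+(\log N)^C(R/N)^c .
$$
The first constant $C$ does not depend on $c$ or $N$. For small $c$ the first term on the right can be absorbed, and the bound on $E_0$ follows.
\end{proof}

We turn to the long scales. In the next two lemmas $t\ge N^{0.95}$, which includes the case $\chi\equiv1$. Put $L=N^{0.9}$ and $\varsigma=\lfloor N^{0.7}\rfloor$.

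\begin{definition}
A linear functional $\ell(u)=\sum\ell_iu_i$ is \emph{tame} if
\begin{itemize}
\item $\sum|\ell_i|\lesssim1$, and the coefficients sum to zero on each ring;
\item the coefficients of the markers sum to zero at each vertex;
\item the coefficients of the particles are $O(1/L)$, and vanish for labels within $L$ of some $a_j$.
\end{itemize}
A vector $v$ is \emph{smooth} if its entries at $x_{r,i}$ and $y_{r,j}$ are $v_r(i)$ and $v_r(a_j)$, where the functions $v_r$ on $\R/N\Z$ are constant within distance $\varsigma$ of each $a_j$ and obey $v_r^{(k)}\lessapprox\varsigma^{-k}$ for $0\le k\le3$.
\end{definition}

Neither notion refers to the sector. For a tame $\ell$, define
$$
\Gamma(\ell)=\sup_v\bigl(2\ell(v)-\|v\|^2\bigr).
$$
The bonds of span one control the differences between the markers of a vertex. Together with \eqref{sob}, this gives $\Gamma(\ell)\lesssim\log N$. So there is a maximizer $v_\ell$, which satisfies $\cB(v_\ell,\cdot)=\ell$. We may take its entries to be $\lessapprox1$.

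\begin{lemma}\label{L:smooth}
If $\ell$ is tame, there is a smooth $v$ with $\|v-v_\ell\|\lesssim N^{-c}$, such that $v-v_\ell$ takes a single value on the markers of each vertex. Changing the central sector changes $\Gamma(\ell)$ by $O(N^{-c})$. The same is true of $\|v\|^2$ for any smooth $v$.
\end{lemma}

\begin{proof}
Near vertex $j$, let $w=v_\ell-v_\ell(y_{r,j})$ on ring $r$. Define $f$ and $z=\eta^2f$ as in case (b) of Proposition~\ref{P:local}, with $R_*$ replaced by $L/2$. Then $\cB(v_\ell,z)=\ell(z)=0$, and the bonds of span greater than $L/8$ contribute $\lessapprox R/L$. This is the analogue of \eqref{weak} with $\kappa_b=c_bV''(d)\asymp d^{-2}$, so that short bonds need no separate treatment.

The same argument now shows that the energy of $v_\ell$ in $B_R$ is $\lessapprox(R/L)^c$. Inserting this in the right side of \eqref{cacc}, and keeping the squares in \eqref{id1}, we get $\|\eta f\|^2\lessapprox(R/L)^c$. Take $R=N^{0.8}$ and subtract $\eta f$ at every vertex. The resulting vector $v_1$ is constant on each ring of each ball $B_R$, and $\|v_1-v_\ell\|\lesssim N^{-c}$.

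Let $\varphi$ be the sixfold convolution of the uniform density on $[-\varsigma/2,\varsigma/2]$. Its integer translates sum to one, and the Fourier transform of its restriction to $\Z$ takes values in $[0,1]$. On each ring put $v_r(x)=\sum_i(v_1)_{r,i}\,\varphi(x-i)$. This defines a smooth vector $v$. The difference $z=v_1-v$ vanishes on the balls $B_{R/2}$. In Fourier variables we see that
$$
\sum z_i^2\lesssim\varsigma\,\cB_0(v_1,v_1)\lessapprox\varsigma
\qquad\text{and}\qquad
\cB_0(z,z)\le\cB_0(z,v_1).
$$
The first bound gives $\ell(z)\lessapprox(\varsigma/L)^{1/2}$. It also shows that crossing bonds contribute $\lessapprox\varsigma/R$ to $\|z\|^2$. Thus, up to errors $O(N^{-c})$,
$$
\|z\|^2=2\cB_0(z,z)\le2\cB_0(z,v_1)=\cB(z,v_1)=\cB(z,v_\ell)=\ell(z)=0 .
$$
This proves the first assertion.

For smooth $v$, neither $\ell(v)$ nor $\cB_0(v,v)$ depends on the sector. Crossing bonds with $d\le\varsigma/2$ have $v(b)=0$. Index the other crossing bonds by their type, initial particle and span. For each span, a change of sector alters $v(b)$ by $\lessapprox1/\varsigma$, except for $\lessapprox1$ bonds with an end near a marker. So $\|v\|^2$ changes by $\lessapprox\sum_{d>\varsigma/2}d^{-2}(d/\varsigma+1)\lessapprox1/\varsigma$. Smooth vectors attain $\Gamma(\ell)$ up to $O(N^{-c})$ in each sector, so $\Gamma(\ell)$ changes by $O(N^{-c})$.
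\end{proof}

\begin{lemma}\label{L:stein}
Let $v$ be smooth. Let $G$ be a $C^1$ function of $u$, invariant under rotation of each ring, with $|G|+\sum_i|\partial_iG|\lessapprox1$ on $\Omega$. Then
\begin{equation}\label{stein}
\lambda\,\E[\cB(v,u)\,G]=\E[\partial_vG]+O(N^{-c}).
\end{equation}
In particular, $\lambda\,\E\,\ell(u)^2=\Gamma(\ell)+O(N^{-c})$ for every tame $\ell$.
\end{lemma}

\begin{proof}
We may assume that $v_r(0)=0$. Let $\cX$ be the vector field that moves each particle or marker at position $x$ on ring $r$ with velocity $v_r(x)$. It is tangent to every face of $\Omega$ except the walls. Therefore
$$
\E[G\,\cX H]=\E[\cX G+G\dv\cX]+\text{negligible}.
$$
Here $\cX G=\partial_vG+O(N^{-c})$. Also $\dv\cX=\sum v_r'(x_{r,i})\lessapprox N\varsigma^{-2}$, because $\int v_r'=0$. It remains to show that $\cX H=\lambda\cB(v,u)+O(N^{-c})$ on $\Omega$.

On one ring, let $K(x,x')=V'(x-x')(v(x)-v(x'))$. Its second derivatives are $\lessapprox\varsigma^{-2}(\varsigma+|x-x'|)^{-1}$, with distance measured on the circle. Expand $\sum_{i<k}K(x_i,x_k)$ to first order about $x_i=i$. The remainder is $\lessapprox N\varsigma^{-2}$. Since $\sum_{k\ne i}V'(i-k)=0$, the constant term vanishes, and so do the terms containing $v'$. What is left is $\cB_0(v,u)$. This deals with the first sum in \eqref{H}.

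By \eqref{cancel}, the second sum contributes $\lambda\sum^\pm\chi(d)(V'(s_b)-V'(d))\,\cX s_b$. If $d\le\varsigma/2$, then $\cX s_b=v(b)=0$. Otherwise $\cX s_b-v(b)\lessapprox1/\varsigma$ and $V'(s_b)-V'(d)-V''(d)u(b)\lessapprox d^{-3}$. The total error is $\lessapprox1/\varsigma$, which proves \eqref{stein}.

For the last assertion take $G=\ell(u)$, and take $v$ from Lemma~\ref{L:smooth}. Lemma~\ref{L:apriori}(ii) allows us to replace $\cB(v,u)$ by $\cB(v_\ell,u)=\ell(u)$.
\end{proof}

We can now evaluate the two factors on the right of \eqref{reduce}.

\begin{proposition}\label{P:Z}
There is a real number $J$, depending only on $\lambda$ and $n$, such that
$$
Z_1^\lambda(p)\big/Z_1^1(p')\longrightarrow e^{-2mJ}
$$
uniformly over central sectors $p$ and $p'$. If $\lambda=1$, then $J=0$.
\end{proposition}

\begin{proof}
We first show that $Z_0^\lambda(p)\to1$. With no markers this is Lemma~\ref{L:cbe}. Inserting the markers of one vertex multiplies $Z_0$ by the product of the mean lengths of the $n$ gaps that receive them. By Proposition~\ref{P:local}(a), each mean is within $o(1)$ of its value in the system with no markers, which is $1$.

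Differentiating along the path of cutoffs gives
$$
\log\frac{Z_0^\lambda(p)}{Z_1^\lambda(p)}=\sum_tJ_t^\lambda(p),\qquad
J_t^\lambda(p)=\int_0^1\E_{t,\theta}\,Q_t\,d\theta,\qquad
Q_t=\lambda\spm_{t/2<d\le t}V(s_b).
$$
There are $O(\log N)$ values of $t$.

\emph{Short scales.} Let $t\le N^{0.96}$. Then $Q_t$ is a sum of $2m$ terms, one for each vertex. By \eqref{cancel} we may replace $V(s)$ by $\phi_d(s)=s/d-\log s$, with a total error $\lessapprox t^2/N^2$. On $\Omega$,
$$
\phi_d(s)-\phi_d(s')\lessapprox\frac1d\,\frac{|s-s'|}{\sqrt{ss'}} .
$$
For $d\lesssim D$ this follows from $|\log(s/s')|\le|s-s'|/\sqrt{ss'}$, and for larger $d$ from $\phi_d'=O(D/d^2)$. There are $O(t^2)$ bonds in the sum, each with $c_b\ge\theta$. Proposition~\ref{P:local}(a) and the Cauchy--Schwarz inequality thus show that the expected terms of any two vertices, in any two systems covered by (a), differ by $O(\theta^{-1/2}N^{-c})$.

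Integrate in $\theta$ and compare $N$ with $2N,4N,\dots$. We obtain numbers $j_t(\lambda)$, independent of $m$ and of the endpoints, such that
\begin{equation}\label{short}
J_t^\lambda(p)=2m\,j_t(\lambda)+O(N^{-c})\qquad\text{for }t\le N^{0.96}.
\end{equation}

\emph{Long scales.} Let $t\ge N^{0.95}$. By Taylor's theorem and \eqref{cancel},
$$
Q_t=\tfrac\lambda2\spm_{t/2<d\le t}V''(d)u(b)^2+O(N^{-c}).
$$
Partition the labels into blocks of length between $L$ and $2L$. Let $\bar u$ be obtained from $u$ by averaging over the particles of each block, leaving the markers alone. A particle begins (or ends) a crossing straight bond of span $d$ exactly when it begins (or ends) a twisted one. So the sum is unchanged if $u(b)^2$ is replaced by $u(b)^2-u_{b_+}^2-u_{b_-}^2$, which is affine in each of $u_{b_+}$ and $u_{b_-}$. The same holds for $\bar u$.

Group the bonds according to their type, the blocks that they join and the vertices that they pass. Discard the groups that have a block within $O(L)$ of some $a_j$, or a span within $O(L)$ of an end of the range of summation. They contribute $\lessapprox L/t$. Each remaining group joins all pairs of particles in two blocks, and on it $V''(d)$ is constant up to a factor $1+O(L/t)$. So we may replace $u$ by $\bar u$. This gives
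$$
Q_t=\lambda\sum_k\alpha_k\ell_k(u)^2+O(N^{-c}),\qquad\sum_k|\alpha_k|\lesssim1 ,
$$
where the functionals $\ell_k(u)=\bar u(b)$ are tame. Central sectors differ by only $O(D^2)$ labels, so $\alpha_k$ and $\ell_k$ can be chosen independently of the sector. Lemmas~\ref{L:smooth} and~\ref{L:stein} now give
\begin{equation}\label{long}
J_t^\lambda(p)=J_t^1(p')+O(N^{-c})\qquad\text{for }t\ge N^{0.95}.
\end{equation}

Given a large $t$, choose $N$ so that both \eqref{short} and \eqref{long} apply. This shows that $j_t(\lambda)-j_t(1)=O(t^{-c})$. Hence $J=\sum_t(j_t(\lambda)-j_t(1))$ converges, and summing \eqref{short} and \eqref{long} over $t$ completes the proof.
\end{proof}

\begin{proposition}\label{P:f}
There are numbers $\nu_N\asymp1$, independent of $\lambda$, such that for every bounded function $h$ on $\Lambda$,
$$
\sum_{p\text{ central}}h(q(p))f_p^\lambda=\nu_N\,\lambda^{(n-1)(2m-1)/2}\sum_{q\in\Lambda}h(q)e^{-\pi\lambda\cE(q)/2}+o(1).
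$$
\end{proposition}

\begin{proof}
Here $\chi\equiv1$. For $2\le j\le 2m$, let $U_{r,j}=u(y_{r,j})-u(y_{r,1})$, and change variables to
$$
S_j=\tfrac1n\sum_rU_{r,j},\qquad T_{r,j}=U_{r,j}-U_{0,j}\quad(r\ne0).
$$
The Jacobian is $1$. At the point $y_{r,j}=a_j$, the vector $T$ takes the value $T^q$ given by $T^q_{r,j}=-\sum_{i<j}q_{r,i}$. Let $p^\circ$ be the sector with $p^\circ_{r,j}=\lfloor a_j\rfloor$, which is invariant under $r\mapsto r+1$.

\emph{Step 1: the quadratic form of $T$.} The components of $T$ are tame. In the sector $p^\circ$, define a matrix $\Gamma_N$ by $\zeta\cdot\Gamma_N\zeta=\Gamma(\zeta\cdot T)$. Equivalently,
$$
T^0\cdot\Gamma_N^{-1}T^0=\min\{\|v\|^2:T(v)=T^0\}.
$$
Smooth vectors that vary on the scale $N$ show that $\Gamma_N^{-1}\lesssim1$. For the converse, average $v$ over the $R_*$ particles on either side of each marker. Averaging over straight bonds shows that these averages agree on ring $r$, up to $O(\|v\|)$, with a single number $\bar v_r$. Averaging over twisted bonds then shows that $v(y_{r,j})-\bar v_r$ is independent of $r$, up to $O(\|v\|)$. So $T(v)\lesssim\|v\|$, and $\Gamma_N\lesssim1$.

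We claim that for each $q\in\Lambda$,
\begin{equation}\label{energy}
T^q\cdot\Gamma_N^{-1}T^q\longrightarrow\pi\cE(q).
\end{equation}
By Lemma~\ref{L:smooth} it suffices to minimize over smooth $v$ with $T(v)=T^q$. The increments of such a $v$ sum to zero around each twisted ring. So $v$ defines a function, up to a constant, on the boundary of each of the $2n$ discs of $\Sigma$. Up to an error $\lessapprox N\varsigma^{-2}$, the quantity $\|v\|^2$ is the sum over the discs of
$$
\frac12\iint\frac{|v(\theta)-v(\theta')|^2}{|e^{i\theta}-e^{i\theta'}|^2}\,d\theta\,d\theta' .
$$
By Douglas' formula, this is $\pi$ times the Dirichlet integral of the harmonic extension. The differentials of these extensions fit together into a closed $L^2$ form in the class $-q$. This gives the lower bound in \eqref{energy}.

Conversely, points have zero capacity. So the harmonic form in the class $-q$ is an $L^2$ limit of smooth closed forms in that class which vanish near the branch points. Their primitives along the inner circles are smooth vectors with $T(v)=T^q$, and this gives the upper bound.

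\emph{Step 2: $S$ is widely spread.} Let $\mu_N$ and $C_N$ be the mean and covariance of $S$ in the sector $p^\circ$. Given a unit vector $\zeta$, let $v$ be the same function $\sum_j\zeta_j\varphi_j$ on every ring. Here $\varphi_j$ is the average of $\asymp\log N$ smooth bumps that equal $1$ near $a_j$, with dyadic widths between $N^{0.8}$ and $N^{0.9}$. Then $S(v)=\zeta$ and $\|v\|^2\lesssim1/\log N$. The coefficients of $\cB(v,\cdot)=2\cB_0(v,\cdot)$ have bounded absolute sum.

Apply \eqref{stein} with $G=\zeta\cdot(S-\mu_N)$, and again with $G=\cB(v,u)$. The Cauchy--Schwarz inequality then gives $C_N\gtrsim\log N$. Put $\tilde S=C_N^{-1/2}(S-\mu_N)$, using the same $\mu_N$ and $C_N$ in every sector.

\emph{Step 3: the law of $\tilde S$ hardly depends on the sector.} Couple a central sector to $p^\circ$ by Proposition~\ref{P:local}(b). Take $R=N/(\log N)^K$ with $K$ large. We have $\kappa_b\gtrsim(Dd)^{-2}$, and \eqref{sob} holds on intervals by reflection. So with probability tending to one, $w$ varies by $o(1)$ over the particles of each ball $B_{2R}$.

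In the coordinates of that proposition, $H$ does not depend on the common marker of a vertex. Given the particles, this marker is uniformly distributed between the last of its $n$ left neighbours and the first of its $n$ right neighbours. Resample it in both systems using the same uniform variable. Then the quantities
$$
u(y_{r,j})-\bigl(\text{average of $u$ on ring $r$ over }p_{r,j}+R<i\le p_{r,j}+2R\bigr)
$$
agree in the two systems up to $o(1)$, in probability. The difference between two of these averages on one ring is a tame functional with $\Gamma\lesssim\log(N/R)$. By Lemma~\ref{L:stein} its second moment is $O(\log\log N)$. In view of Step 2, the two copies of $\tilde S$ differ by $o(1)$ in probability.

\emph{Step 4: $T$ is asymptotically Gaussian and independent of $\tilde S$.} Fix $\zeta$, and take the vector $v$ of Lemma~\ref{L:smooth} for $\ell=\zeta\cdot T$ in the sector $p^\circ$. Subtract its average over the rings. By symmetry this does not increase $\|v\|$. It leaves $T(v)$ unchanged and makes $S(v)=0$. By Lemma~\ref{L:smooth}, in every central sector,
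$$
\|v-v_\ell\|^2=\Gamma(\ell)-2\ell(v)+\|v\|^2\lesssim N^{-c}.
$$
Let $\phi(s)=\E\exp(is\,\zeta\cdot T+i\zeta'\cdot\tilde S)$. Then \eqref{stein} and Lemma~\ref{L:apriori}(ii) give $\lambda\phi'(s)=-s(\zeta\cdot\Gamma_N\zeta)\phi(s)+o(1)$. Hence
$$
\phi(1)=e^{-\zeta\cdot\Gamma_N\zeta/(2\lambda)}\phi(0)+o(1).
$$

\emph{Step 5: summation.} It suffices to work along a subsequence on which $\Gamma_N\to\Gamma_\infty$ and the law of $\tilde S$ in the sector $p^\circ$ converges. That law is log-concave and isotropic, so its limit has a density $F$. By Steps 3 and 4, along any sequence of central sectors, the law of $(\tilde S,T)$ converges to the product of $F$ and the centred Gaussian with covariance $\Gamma_\infty/\lambda$. By (L4), the densities converge locally uniformly away from a null set, and they have a common exponential bound. Since the sequence of sectors is arbitrary, both statements hold uniformly over central sectors.

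Fix $q$ and let the row $p_{0,\cdot}$ vary. The values of $S$ at $y_{r,j}=a_j$ run through a translate of $\Z^{2m-1}$. Since $\mu_N$ and $C_N^{1/2}$ are $O(D)$, the central sectors cover every bounded range of $\tilde S$. So the sum of $f_p^\lambda$ is a Riemann sum in $\tilde S$ whose mesh tends to zero. It converges to $\int F=1$ times the Gaussian density at $T^q$. The exponential bound allows us to sum over $q$. By \eqref{energy}, the result follows with $\nu_N=\det(2\pi\Gamma_N)^{-1/2}$.
\end{proof}

\section{Main Theorem and Applications}

Recall that $\tau=\tau_1+i\tau_2$ is the period matrix of $\Sigma$, and write $\Theta(\tau)=\sum_{\bk\in\Z^g}e^{i\pi\bk\cdot\tau\bk}$.

\begin{theorem}\label{T:main}
For each $\lambda>0$ and each integer $n\ge2$ there is a constant $C_{\lambda,n}>0$ with the following property. For every $m\ge1$ and all distinct endpoints $z_1,\dots,z_{2m}$,
\begin{equation}\label{main}
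\lim_{N\to\infty}N^{m\Delta}\Tr\rho_A^n=C_{\lambda,n}^m\,\cF\,\prod_{i<j}|z_i-z_j|^{(-1)^{i+j}\Delta},
\end{equation}
where $\Delta=\frac16(n-\frac1n)$ and
\begin{equation}\label{F}
\cF=\frac1{|\Theta(\tau)|^2}\sum_{\ba,\bk\in\Z^g}\exp\Bigl\{-\tfrac{\pi\lambda}2\,\ba\cdot\tau_2\ba-\tfrac{2\pi}\lambda\,\bk\cdot\tau_2\bk+2\pi i\,\bk\cdot\tau_1\ba\Bigr\}.
\end{equation}
For $m=1$ this means $\cF=1$.
\end{theorem}

\begin{proof}
Put $P_N=\nu_NZ_1^1(p^\circ)$, which does not depend on $\lambda$, and put $\gamma_\lambda=\lambda^{(n-1)/2}e^{-2J}$. Note that $(n-1)(2m-1)=g+m(n-1)$. Combining \eqref{reduce} with Propositions~\ref{P:Z} and~\ref{P:f} gives
$$
\sum_ph(q(p))W_\lambda(p)=P_N\Bigl(\gamma_\lambda^m\,\lambda^{g/2}\sum_{q\in\Lambda}h(q)e^{-\pi\lambda\cE(q)/2}+o(1)\Bigr)+\text{negligible}.
$$
We use this three times. With $\lambda=1$ and $h=1$, Lemma~\ref{L:free} shows that $P_N\asymp N^{-m\Delta}$. With $\lambda=1$ and $h=(-1)^s$, the same lemma shows that the signed lattice sum is positive, and it determines $P_N$ up to a factor $1+o(1)$. Finally, general $\lambda$ and $h=1$ give \eqref{main} with $C_{\lambda,n}=\gamma_\lambda C_{1,n}$ and
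$$
\cF=\lambda^{g/2}\sum_{q\in\Lambda}e^{-\pi\lambda\cE(q)/2}\Big/\sum_{q\in\Lambda}(-1)^{s(q)}e^{-\pi\cE(q)/2}.
$$

Now insert \eqref{hodge} and apply Poisson summation in $\bb$. The numerator becomes $\det(2\tau_2)^{1/2}$ times the sum in \eqref{F}. The denominator becomes $\det(2\tau_2)^{1/2}$ times
$$
\sum_{\ba,\bk}\exp\Bigl\{-\tfrac\pi2\ba\cdot\tau_2\ba-2\pi(\bk+\tfrac\ba2)\cdot\tau_2(\bk+\tfrac\ba2)+2\pi i(\bk+\tfrac\ba2)\cdot\tau_1\ba\Bigr\}.
$$
In the variables $\bk+\ba$ and $\bk$, this sum is $|\Theta(\tau)|^2$.
\end{proof}

With one arc we obtain the formula of \cite{CC} with central charge one, including the existence of the additive constant.

\begin{corollary}
If $A$ is a single arc, then for every $\lambda>0$ and every integer $n\ge2$,
$$
S_n(A)=\tfrac16\bigl(1+\tfrac1n\bigr)\log\bigl(N|z_1-z_2|\bigr)+\tfrac1{1-n}\log C_{\lambda,n}+o(1).
$$
\end{corollary}

With two arcs the constant cancels from the mutual information, and the period matrix is explicit. The result is the formula of \cite{CCT}, with their parameter $\eta$ equal to $\lambda/2$.

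\begin{corollary}\label{C:two}
Let $m=2$, let $\xi$ be as in Theorem~\ref{T:intro}, and let $F_\alpha(\xi)={}_2F_1(\alpha,1-\alpha;1;\xi)$. Then for every $\lambda>0$ and every integer $n\ge2$,
\begin{multline*}
\lim_{N\to\infty}\bigl[S_n(I_1)+S_n(I_3)-S_n(I_1\cup I_3)\bigr]\\
=-\frac{n+1}{6n}\log(1-\xi)+\frac1{n-1}\log\frac{\Theta(\lambda\tau/2)\,\Theta(2\tau/\lambda)}{\Theta(\tau)^2},
\end{multline*}
where, for $1\le r,r'\le n-1$,
$$
\tau_{rr'}=\frac{2i}n\sum_{l=1}^{n-1}\sin\Bigl(\frac{\pi l}n\Bigr)\frac{F_{l/n}(1-\xi)}{F_{l/n}(\xi)}\cos\Bigl(\frac{2\pi l(r-r')}n\Bigr).
$$
\end{corollary}

\begin{proof}
By Ptolemy's theorem, $1-\xi=|z_2-z_3||z_1-z_4|/(|z_1-z_3||z_2-z_4|)$. In view of Theorem~\ref{T:main}, it only remains to compute $\tau$. We use the coordinates $\ba_r=q_{r,1}$.

Map the unit disc to the upper half-plane, sending the endpoints to $0,\xi,1,\infty$. The harmonic form in the class $q$ gives forms $\omega_r$ on $n$ copies of the plane cut along $A$. For $\alpha=l/n$, put $\hat\omega=n^{-1/2}\sum_re^{2\pi i\alpha r}\omega_r$, and define $\hat q_j$ in the same way. The component with $l=0$ vanishes. For $l\ne0$, the boundary values of $\hat\omega$ on $A$ from below are $e^{-2\pi i\alpha}$ times those from above.

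The form
$$
\phi_\alpha=z^{-\alpha}(z-\xi)^{\alpha-1}(1-z)^{-\alpha}\,dz,
$$
taken positive on $(\xi,1)$, has this property, and so does $\overline{\phi_{1-\alpha}}$. As $l$ varies we obtain $2g$ independent harmonic forms. Therefore $\hat\omega=c_1\phi_\alpha+c_2\overline{\phi_{1-\alpha}}$. With $\sigma=\pi/\sin\pi\alpha$, Euler's integral gives
$$
\hat q_1=e^{i\pi\alpha}\sigma F_\alpha(\xi)(c_2-c_1),\qquad \hat q_2=\sigma F_\alpha(1-\xi)(c_1+c_2).
$$

A primitive of $\phi_\alpha$ maps each half-plane onto a parallelogram with sides $\sigma F_\alpha(\xi)$ and $\sigma F_\alpha(1-\xi)$ and angle $\pi\alpha$. So the squared norm of $\hat\omega$ is $4(|c_1|^2+|c_2|^2)$ times the area of this parallelogram. Summing over $l$ gives
$$
\cE(q)=\sum_{l=1}^{n-1}2\sin(\pi\alpha)\Bigl[\frac{F_\alpha(1-\xi)}{F_\alpha(\xi)}|\hat q_1|^2+\frac{F_\alpha(\xi)}{F_\alpha(1-\xi)}|\hat q_2|^2\Bigr].
$$
There is no cross term, so $\tau_1=0$ by \eqref{hodge}. The terms in $\hat q_1$ give the stated value of $\tau_2$.
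\end{proof}

Taking $n=2$ gives Theorem~\ref{T:intro}. The corollary also shows that the limiting mutual information of two arcs is the same at the couplings $\lambda$ and $4/\lambda$, and that the theta functions cancel when $\lambda=2$.

\end{document}
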